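\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{{\Q_p}}
\newcommand{\Zp}{{\Z_p}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bk}{\mathbf k}
\newcommand{\bL}{\mathbf L}
\newcommand{\bY}{\mathbf Y}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
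\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Local monodromy and Mazur's finite generation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazur conjectured that an abelian variety has finitely generated Mordell--Weil group over the cyclotomic $\Zp$-extension of a number field. We prove this for geometrically simple abelian varieties, under a monodromy condition on the local-local part of the $p$-divisible group at one place above $p$. This part may have height two, whatever the dimension of the variety. Nothing is assumed about Selmer groups or modularity. For odd $p\equiv 2\pmod 3$, the conjecture follows for a positive proportion of hyperelliptic Jacobians over $\Q$ of every genus $g\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

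The aim of this paper is to show that the Mordell--Weil rank of an abelian variety can be bounded in the cyclotomic $\Zp$-tower using only the restriction of its Tate module to the decomposition groups at~$p$. A single non-solvable piece of these local representations suffices, provided that it is independent of the remaining pieces.

\subsection{Background}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $K_\infty/K$ be the cyclotomic $\Zp$-extension. Mazur's conjecture \cite{Mazur} asserts that $A(K_\infty)$ is finitely generated. For modular abelian varieties over abelian fields it is a theorem of Kato \cite{Kato} and Rohrlich \cite{Rohrlich}, whose work combines an Euler system with the non-vanishing of twisted $L$-values. Neither ingredient is available in general.

At ordinary primes the conjecture follows if the Selmer group over $K_\infty$ is cotorsion. At non-ordinary primes that group is not cotorsion, and the literature has taken two directions. Perrin-Riou \cite{PR}, Kim \cite{Kim} and Im--Kim \cite{IK} estimate the rate of growth of the rank. Lei--Ponsinet \cite{LP} and Lei--Lim \cite{LL} prove that it is bounded, assuming among other things that certain signed Selmer groups are cotorsion. Our hypotheses involve no Selmer group.

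\subsection{The main theorem}\label{ss:main}
Put $U=V_pA$, with the Weil pairing $U\times U\to\Qp(1)$ of a polarization, and fix a place $v\mid p$ of $K$. Let $U^+$ be the largest $G_{K_v}$-subrepresentation of $U$ with $\mathrm{Fil}^0\DdR(U^+)=0$. It is isotropic, by consideration of Hodge--Tate weights. Put
\[U^0=(U^+)^\perp,\qquad W=U^0/U^+ .\]
Thus $W$ is symplectic, of dimension $2h$ say. If $A$ has potentially good reduction at $v$, then $W$ is the rational Tate module of the local-local part of $A[p^\infty]$, and $g-h$ is the $p$-rank of the reduction. Consider the representation
\[V_A=\Ind_{K_v}^{\Qp}W\ \oplus\bigoplus_{w\mid p,\ w\neq v}\Ind_{K_w}^{\Qp}U\]
of $G_\Qp$. As a vector space, its first summand is a direct sum of copies $W_\sigma$ of $W$, indexed by $\sigma\in G_\Qp/G_{K_v}$.

\begin{defn}
We say that $v$ is \emph{generic} for $A$ if:
\begin{itemize}
\item[(G1)] $W\neq0$, and $K_v\cap\Qp(\mu_{p^\infty})=\Qp$;
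\item[(G2)] for one (equivalently, every) $\sigma$, the Zariski closure of the image of $G_\Qp$ in $\GL(V_A)$ contains $\Sp(W_\sigma)$, acting trivially on all the other summands.
\end{itemize}
\end{defn}

\begin{example}\label{ex}
Suppose that $K_v=\Qp$, that $\dim W=2$, and that $v$ is the only place above $p$ whose decomposition group has non-solvable image in $\GL(U)$. Then $v$ is generic. Indeed, a virtually solvable image of a local Galois group is solvable, and the images on $U^+$ and $U/U^0$ are virtually abelian. Hence the Zariski closure in $\GL(W)$ contains $\SL(W)$, and the derived series of the Zariski closure in $\GL(V_A)$ stabilizes at $\SL(W)\times1$.
\end{example}

\begin{thm}\label{main}
Let $A$ be a geometrically simple abelian variety over a number field $K$, and let $p$ be any prime. If some place above $p$ is generic for $A$, then $A(K_\infty)$ is finitely generated.
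\end{thm}

Here are two concrete consequences. In both, $p$ is odd and $p\equiv2\pmod3$.

\begin{cor}\label{cor:ell}
Let $K$ be any number field with a place $v$ such that $K_v=\Qp$. Let $E/K$ be an elliptic curve with $j(E)\ne0$, such that $v(j(E))$ is positive and prime to $3$. Assume that $E$ has potentially ordinary or potentially multiplicative reduction at the other places above $p$. Then $E(K_\infty)$ is finitely generated.
\end{cor}

\begin{cor}\label{cor:hyp}
Let $g\ge2$. Order the polynomials $f\in\Z[x]$ of degree $2g+1$ by the size of their largest coefficient. For a positive proportion of them, the Jacobian of $y^2=f(x)$ has finitely generated Mordell--Weil group over the cyclotomic $\Zp$-extension of $\Q$.
\end{cor}

\subsection{The method}
At the $n$th layer of the tower, the local image of the Selmer group is the intersection of two half-dimensional subspaces of local cohomology: the image $Y_n$ of global cohomology, and the Bloch--Kato subspace $L_n$. Almost nothing is known about the $Y_n$, except that they are specializations of one module over the Iwasawa algebra.

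The $L_n$ behave quite differently. Theorem~\ref{local} shows that the polynomial relations which hold along infinitely many of them, with Iwasawa functions as coefficients, are invariant under the derived group of the local monodromy group. This can be seen as a non-linear relative of Berger's theorem on universal norms \cite{Berger}. The proof rests on Colmez's change of variables for $(\varphi,\Gamma)$-modules \cite{Colmez}, and on the observation that $L_n$ is defined over a smaller cyclotomic field than one would expect. The idea of exploiting such a drop in the field of definition is familiar from the work of Rohrlich \cite{Rohrlich} and Sinnott \cite{Sinnott}.

Under (G2) it follows that the two subspaces are transverse in the direction of $W$ for all large $n$. The logarithms of all the new points therefore lie in a fixed proper subspace of $\Lie A$. A transcendence argument, in the manner of Waldschmidt \cite{Wal83,Wal11}, shows that such points form a group of finite rank.

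\subsection{Limits of the method}
We do not prove Mazur's conjecture in full. The argument says nothing when all the decomposition groups at $p$ have solvable image, and in particular when the reduction is ordinary. It also needs the independence in (G2), which may be lost when $K$ is enlarged.

\subsection{Outline of the paper}
Section~\ref{s:phi} describes the local conditions by means of $(\varphi,\Gamma)$-modules, and Section~\ref{s:closure} studies their Zariski closure. Sections~\ref{s:lin} and~\ref{s:trans} supply the linear algebra and the transcendence result. Theorem~\ref{main} is proved in Section~\ref{s:global}, and the corollaries in Section~\ref{s:ex}.

\subsection{Notation}\label{ss:not}

\subsubsection{Cyclotomic fields}
Put $c=1$ if $p$ is odd and $c=2$ if $p=2$. Fix compatible primitive $p^j$th roots of unity $\zeta_j$, and put $C_j=\Qp(\zeta_j)$. Let $\cH\subset G_\Qp$ be the kernel of the cyclotomic character, and identify $\Gamma=G_\Qp/\cH$ with $\Z_p^\times$. For $m\ge c$, the group $\Gamma_m=1+p^m\Zp$ is generated by $\gamma_m=\exp(p^m)$. Write $\gamma=\gamma_c$ and $\Gamma=\Delta\times\Gamma_c$. Let $\Lambda=\Zp[[\Gamma_c]]=\Zp[[T]]$, with $T=\gamma-1$, and let $k_n$ be the field $\Lambda[1/p]/\Phi_{p^n}(\gamma)$. The layer of degree $p^n$ in the cyclotomic $\Zp$-extension of $\Q$ is denoted by $\Q_{(n)}$.

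\subsubsection{Galois cohomology}
For a rational or $p$-adic representation of $\Gamma_c/\Gamma_{n+c}$, the \emph{primitive part} is the direct summand killed by $\Phi_{p^n}(\gamma)$. If $V$ is a $d$-dimensional $\Qp$-representation of $G_\Qp$, then $H_n(V)$ denotes the primitive part of $H^1(\Qp\Q_{(n)},V)$, and $\HIw(V)$ denotes the Iwasawa cohomology of the $\Zp$-extension. The latter is a finitely generated $\Lambda[1/p]$-module of rank $d$.

For large $n$ the primitive parts of $H^0$ and $H^2$ vanish. Consequently, for large $n$, the functor $H_n$ is exact on any given short exact sequence, and
\[H_n(V)=k_n\otimes_\Lambda\HIw(V)\]
has dimension $d$ over $k_n$. If $V$ is de Rham, then $L_n(V)\subset H_n(V)$ denotes the kernel of the dual exponential map $\exp^*$.

\section{$(\varphi,\Gamma)$-modules and local conditions}\label{s:phi}

In this section and the next, $V$ is any de Rham representation of $G_\Qp$, of dimension $d$.

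\subsection{Overconvergence}
Let $\cO_\cE$ be the $p$-adic completion of $\Zp((X))$, and let $\cE=\cO_\cE[1/p]$. Let $\bB$ be the completed maximal unramified extension of $\cE$, with its usual actions of $\varphi$ and $G_\Qp$. Put $D=D(V)=(\bB\otimes V)^\cH$, so that $\bB\otimes_\cE D=\bB\otimes V$. A stable lattice in $V$ gives a lattice $D^\circ\subset D$.

For an integer $a\ge1$, let $R_a$ be the ring of series $f=\sum f_iX^i\in\cO_\cE$ such that $av_p(f_i)+i\to\infty$ as $i\to-\infty$. It is complete for the valuation $w_a(f)=\min_i(av_p(f_i)+i)$. The union $\cE^\dagger=\bigcup_aR_a[1/p]$ is a henselian discretely valued field with completion $\cE$. We use the following results of Fontaine and Cherbonnier--Colmez \cite{CC1,CC2}.
\begin{enumerate}
\item There are a basis $e_1,\dots,e_d$ of $D^\circ$ and an integer $a_0$ such that $\Gamma$ acts continuously on $N_a=\bigoplus R_ae_i$ for $a\ge a_0$. The space $D^\dagger=\bigoplus\cE^\dagger e_i$ satisfies $D^\dagger=\bigoplus_{b\bmod p^m}(1+X)^b\varphi^m(D^\dagger)$ for every $m$.
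\item We have $D^{\psi=1}\subset D^\dagger$, and $D^{\psi=1}$ is the Iwasawa cohomology of $V$ over $\Qp(\mu_{p^\infty})$. We identify $\HIw(V)$ with $(D^{\psi=1})^\Delta$.
\item For $j$ large in terms of $a$, there is a $\Gamma$-equivariant map $\iota_j:N_a[1/p]\to C_j((t))\otimes\DdR(V)$. It is semilinear for $X\mapsto\zeta_je^{t/p^j}-1$, and $\iota_{j+1}\circ\varphi=\iota_j$. The coefficient $\partial_j$ of $t^0$ in $\iota_j$ is continuous on $N_a$.
\item If $z\in D^{\psi=1}$ has image $z_j$ in $H^1(C_j,V)$, then $\exp^*(z_j)=p^{-j}\partial_j(z)$ for large $j$.
\end{enumerate}
We extend $w_a$ to $N_a$ by taking the minimum over the coordinates.

\subsection{A change of variables}
For $m\ge c$ put
\[D_m=(1+X)\varphi^m(D),\qquad M_m=(1+X)\varphi^m(D^\dagger),\qquad M=M(V)=M_c .\]
Both $D_m$ and $M_m$ are stable under $\Gamma_m$, and $M=\bigoplus_{0\le i<p^{m-c}}\gamma^iM_m$.

Colmez \cite[\S V.1]{Colmez} regards $D$ as the sections of a sheaf on $\Zp$, with sections $(1+X)^b\varphi^m(D)$ over $b+p^m\Zp$. He attaches to each diffeomorphism between compact open sets a direct image map. This map is continuous for the weak topology, is functorial in $D$, and is compatible with composition and restriction. Translation by $1$ gives multiplication by $1+X$, and multiplication by $\gamma$ gives the action of $\gamma$. Applied to $b\mapsto\exp(p^cb)$, the construction yields a $\Qp$-linear homeomorphism $\Theta:D\to D_c$ such that
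\[\Theta((1+X)x)=\gamma\,\Theta(x),\qquad\Theta(\varphi^{m-c}(D))=D_m .\]
We use $\Theta$ to make $D_c$ into an $\cE$-vector space. The variable then acts as $T=\gamma-1$, and \emph{we write elements of $\cE$ as series in $T$ when they act in this way}. This action extends that of $\Lambda$.

Put $F=\cE^\dagger$, and let $F_m=\varphi^{m-c}(F)$ be the field of overconvergent series in $T_m=\gamma_m-1$. The elements $\gamma^i$ with $0\le i<p^{m-c}$ form a basis of $F$ over $F_m$.

\begin{lem}\label{lem:M}
For large $m$, the space $M_m$ is a $d$-dimensional $F_m$-subspace of $D_c$. Consequently $M=F\otimes_{F_m}M_m$, and $\cE\otimes_FM=D_c$.
\end{lem}

\begin{proof}
Identify $M_m$ with $D^\dagger$ by $y\mapsto(1+X)\varphi^m(y)$. Then $\gamma_m$ acts by $y\mapsto(1+X)^{u}\gamma_m(y)$, where $u=(\exp(p^m)-1)/p^m$. For large $m$, each of
\[(1+X)^{u-1}-1,\qquad\gamma_m(X)/X-1,\qquad\gamma_m(e_i)-e_i\]
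has $w_{a_0}\ge2$, and hence $w_a\ge2$ for all $a\ge a_0$. Therefore $w_a(T_my-Xy)\ge w_a(y)+2$ for $y\in N_a$. It follows that $T_m$ is bijective on $N_a$, and that $w_a(T_m^iy-X^iy)\ge w_a(y)+i+1$ for all $i\in\Z$.

Thus $f(T_m)y$ converges for $f\in R_a$, and
\[w_a\bigl(f(T_m)y-f(X)y\bigr)\ge w_a(f)+w_a(y)+1 .\]
The map $(f_i)\mapsto\sum f_i(T_m)e_i$ from $R_a^d$ to $N_a$ differs from the obvious isomorphism by a contraction, so it is bijective. Convergence for $w_a$ implies weak convergence, so this action of $F_m$ is the one defined by $\Theta$. This proves the first two assertions. The last holds because $M$ is $p$-adically dense in $D_c$.
\end{proof}

For $z\in D$, let $z'$ be its component in the summand $D_c$ of $D=\bigoplus_b(1+X)^b\varphi^c(D)$. The following lemma is also due to Colmez; we include the argument.

\begin{lem}\label{lem:Iw}
The map $z\mapsto z'$ induces an isomorphism $F\otimes_\Lambda\HIw(V)\cong M$.
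\end{lem}

\begin{proof}
Both sides have dimension $d$, so it is enough to show that the $z'$ span $D_c$ over $\cE$. Put $D_c^\circ=D_c\cap D^\circ$. If $x\in D_c^\circ/p$ is close enough to $0$, then $\sum_{i\ge0}\varphi^i(x)$ converges to an element of $(D^\circ/p)^{\psi=1}$. Since $D^\circ/(\psi-1)$ is finitely generated over $\Zp$, the map $(D^\circ)^{\psi=1}\to(D^\circ/p)^{\psi=1}$ has finite cokernel. So this element lifts whenever $x$ lies in a certain subgroup of finite index in a neighbourhood of $0$.

Summing a lift over $\Delta$ gives $z\in\HIw(V)$ with $z'\equiv x\pmod p$. These $x$ span $D_c^\circ/p$ over $\F_p((T))$, and Nakayama's lemma concludes the proof.
\end{proof}

\subsection{Evaluation at the $n$th layer}\label{ss:eval}
For $n>m\ge c$ put
\[S_{n,m}=\zeta_{n+c}\,C_{n+c-m}\subset C_{n+c},\qquad S_n=S_{n,c}.\]
Then $S_n=\bigoplus_{0\le i<p^{m-c}}\gamma^iS_{n,m}$. The element $\gamma^{p^{n-1}}$ acts on $S_n$ as multiplication by a primitive $p$th root of unity, so $S_n$ is a $k_n$-vector space. Let $k_{n,m}=\Qp[\gamma_m]\subset k_n$. The same elements $\gamma^i$ form a basis of $k_n$ over $k_{n,m}$, and therefore
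\[S_n=k_n\otimes_{k_{n,m}}S_{n,m}.\]
Any $f\in F$ converges at the image of $T$ in $k_n$ when $n$ is large. We write $f(n)\in k_n$ for its value, which lies in $k_{n,m}$ if $f\in F_m$. For $x\in M$ and large $n$, put $\lambda_n(x)=\partial_{n+c}(x)$.

\begin{lem}\label{lem:eval}
Fix $m\ge c$, $y\in M_m$, $x\in M$ and $f\in F$. For all large $n$:
\begin{enumerate}
\item $\lambda_n(y)\in S_{n,m}\otimes\DdR(V)$;
\item $\lambda_n(fx)=f(n)\lambda_n(x)$;
\item $L_n(V)$ is the kernel of the $k_n$-linear map $H_n(V)\to S_n\otimes\DdR(V)$ induced by $z\mapsto\lambda_n(z')$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the formula
\[\iota_{n+c}\bigl((1+X)\varphi^m(y_0)\bigr)=\zeta_{n+c}\,e^{t/p^{n+c}}\iota_{n+c-m}(y_0).\]
For (2), equivariance under $\gamma$ reduces us to the case $f\in F_{m'}$ and $x\in M_{m'}$, with $m'$ large. The series defining $fx$ then converges in some $N_a[1/p]$, by the proof of Lemma~\ref{lem:M}. The claim follows by continuity and equivariance.

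For (3), write $z\in\HIw(V)$ as $z=\varphi(z)+\sum_{\delta\in\Delta}\delta z'$. Then
\[\partial_{n+c}(z)=\partial_{n+c-1}(z)+\sum_{\delta\in\Delta}\delta\lambda_n(z').\]
The first term on the right has zero primitive part. The subspaces $\delta S_n$ are primitive and in direct sum. Now apply the formula for $\exp^*$ to finitely many generators of $\HIw(V)$.
\end{proof}

\section{The Zariski closure of the local conditions}\label{s:closure}

\subsection{Passage to the limit}
Fix a non-principal ultrafilter on the positive integers. Let $\bk$, $\bk_m$, $\mathbf S$, $\mathbf S_m$ and $\bL(V)$ be the ultraproducts over $n$ of $k_n$, $k_{n,m}$, $S_n$, $S_{n,m}$ and $L_n(V)$. Evaluation embeds $F$ in the field $\bk$, and $F_m$ in $\bk_m$. By Lemma~\ref{lem:Iw}, the ultraproduct of the $H_n(V)$ is $\bk\otimes_FM$, functorially in $V$.

Thus $\bL(V)$ is a $\bk$-point of the Grassmannian $\Gr_r(M)$, for some $r$. Let $Z(V)\subset\Gr_r(M)$ be the smallest closed $F$-subvariety containing this point. By means of $\Theta$ we identify
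\[\bB\otimes_FM=\bB\otimes_\cE D=\bB\otimes_\Qp V .\]

\begin{thm}\label{local}
Let $\bG\subset\GL(V)$ be the Zariski closure of the image of $G_\Qp$. Then $Z(V)_\bB\subset\Gr_r(V)_\bB$ is stable under the derived group of $\bG$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:eval}, the $\lambda_n$ define a $\bk$-linear map $\bk\otimes_FM\to\mathbf S\otimes\DdR(V)$ with kernel $\bL(V)$. Let $m$ be large. By Lemma~\ref{lem:M} and \S\ref{ss:eval}, this map is the base change to $\bk$ of a $\bk_m$-linear map
\[\bk_m\otimes_{F_m}M_m\longrightarrow\mathbf S_m\otimes\DdR(V).\]
Hence $\bL(V)$ has Pl\"ucker coordinates in $\bk_m$ with respect to any $F_m$-basis of $M_m$.

Fix a degree, and let $I$ be the $F$-space of forms of that degree on $\bigwedge^rM$ which vanish at $\bL(V)$. Write $P\in I$ as $\sum_{0\le i<p^{m-c}}\gamma^iP_i$, where the $P_i$ have coefficients in $F_m$. The $\gamma^i$ are linearly independent over $\bk_m$, so each $P_i$ lies in $I$. Therefore $I$ is defined over $F_m$.

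Now $\Theta^{-1}(M_m)\subset\varphi^{m-c}(\bB)\otimes V$. So if we use coordinates coming from a basis of $V$, the space $\bB\otimes_FI$ is defined over $\varphi^{m-c}(\bB)$ for all large $m$. Its reduced echelon basis then has coefficients in
\[\bigcap_s\varphi^s(\bB)=W(\overline{\F}_p)[1/p].\]
This equality holds because $\overline\F_p$ is the largest perfect subfield of $\F_p((X))^{\mathrm{sep}}$.

The diagonal action of $\cH$ on $\bB\otimes V$ fixes $D$, and so preserves $\bB\otimes_FI$. The subgroup $G_{\Q_p^{\mathrm{ab}}}\subset\cH$ acts trivially on $W(\overline\F_p)$. On the echelon basis its diagonal action therefore agrees with its $\bB$-linear action through $V$. It follows that the $\bB$-linear action preserves $\bB\otimes_FI$, in every degree. Finally, the Zariski closure of the image of $G_{\Q_p^{\mathrm{ab}}}$ contains the derived group of $\bG$.
\end{proof}

To apply the theorem we need a field containing both $\bk$ and $\bB$. The next lemma provides one over which the summands of an induced representation remain conjugate. Let $K_v/\Qp$ be a finite extension with $K_v\cap\Qp(\mu_{p^\infty})=\Qp$. Put $\cE'=\bB^{\cH\cap G_{K_v}}$, which is an unramified extension of $\cE$ of degree $[K_v:\Qp]$.

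\begin{lem}\label{lem:field}
There is an algebraically closed field $\Omega$, containing $\bk$ and $\bB$ compatibly over $F$, such that $\Aut(\Omega/\bk\cE)$ acts transitively on the $\cE$-embeddings of $\cE'$ in $\Omega$.
\end{lem}

\begin{proof}
It suffices to show that $\cE'\otimes_F\bk$ is a domain. For then $\cE\otimes_F\bk$ is a domain, its fraction field is linearly disjoint from $\cE'$ over $\cE$, and we may take for $\Omega$ any algebraically closed extension of $\cE$ containing both this field and $\bB$.

The residue field of $\cE'$ is generated over some $\F_q((T))$ by a root of a separable Eisenstein polynomial. Lift it to a monic polynomial $P\in\Z_q[[T]][y]$ whose lower coefficients are divisible by $T$, and whose constant term is $T$ times a unit. Put $F'=(F\otimes\Q_q)[y]/P$, so that $\cE\otimes_FF'\cong\cE'$.

Since $T$ is a uniformizer of the field $k_n\otimes\Q_q$, the polynomial $P$ is Eisenstein over that field. Hence $F'\otimes_F\bk$ is a field. On the other hand, $F'$ is henselian of characteristic zero, with completion $\cE'$. It is therefore algebraically closed in $\cE'$, and the extension $\cE'/F'$ is regular. So $\cE'\otimes_{F'}(F'\otimes_F\bk)$ is a domain.
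\end{proof}

\section{Transversality}\label{s:lin}

Let $(W_\sigma)_{\sigma\in\Sigma}$ be a finite family of symplectic spaces of dimension $2h$ over an algebraically closed field. For $I\subset\Sigma$ put $W_I=\bigoplus_{\sigma\in I}W_\sigma$. A subspace $Y\subset W_\Sigma$ is called \emph{balanced} if $\dim(Y\cap W_I)\le h|I|$ for every $I$.

\begin{lem}\label{lem:bal}
Suppose that $\dim Y=h|\Sigma|$, and that $Y$ is stable under a group of semilinear automorphisms of $W_\Sigma$ which permutes the $W_\sigma$ transitively. Then $Y$ is balanced.
\end{lem}

\begin{proof}
The function $e(I)=\dim(Y\cap W_I)-h|I|$ satisfies $e(I\cup J)+e(I\cap J)\ge e(I)+e(J)$. So there is a largest set on which $e$ attains its maximum. This set is invariant under the group, and is thus $\emptyset$ or $\Sigma$. As $e(\emptyset)=e(\Sigma)=0$, the maximum is $0$.
\end{proof}

\begin{prop}\label{prop:lin}
Let $Y$ and $L$ be balanced subspaces of dimension $h|\Sigma|$. Then $Y\cap sL=0$ for all $s$ in a dense open subset of $\prod_\sigma\Sp(W_\sigma)$.
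\end{prop}

\begin{proof}
We first note that a general Lagrangian of $W_\sigma$ meets a given subspace $C\subset W_\sigma$ in dimension $\max(0,\dim C-h)$. It is enough to treat the case $\dim C=h$. The closure of the $\Sp(W_\sigma)$-orbit of $C$ contains a point fixed by a Borel subgroup, and such a point is a Lagrangian. This Lagrangian has a Lagrangian complement. Hence so does some translate of $C$, and so does $C$.

Next we show, by induction on $|\Sigma|$, that a balanced subspace $Y$ of any dimension meets some sum of Lagrangians $\bigoplus\Lambda_\sigma$ trivially. Put $b_I=\dim(Y\cap W_I)$. Fix $\tau\in\Sigma$ and a general Lagrangian $\Lambda_\tau\subset W_\tau$. For $\tau\notin I$, apply the previous paragraph to the projection of $Y\cap W_{I\cup\{\tau\}}$ to $W_\tau$. This gives
\[\dim\bigl(Y\cap(\Lambda_\tau\oplus W_I)\bigr)=\max(b_I,\ b_{I\cup\{\tau\}}-h)\le h|I| .\]
So $Y\cap(\Lambda_\tau\oplus W_{\Sigma\setminus\{\tau\}})$ projects isomorphically onto a balanced subspace of $W_{\Sigma\setminus\{\tau\}}$, and the induction applies.

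Transversality is an open condition on the irreducible variety of sums of Lagrangians. We can therefore choose such a sum $\Lambda^-$ transverse to $L$, and another, $\Lambda^+$, transverse to both $\Lambda^-$ and $Y$. Let $s_t\in\prod\Sp(W_\sigma)$ act by $t^{\pm1}$ on $\Lambda^\pm$. Since $L$ is the graph of a map $\Lambda^+\to\Lambda^-$, the subspace $s_tL$ tends to $\Lambda^+$ as $t\to\infty$. Hence $Y\cap s_tL=0$ for general $t$.
\end{proof}

\section{Algebraic points on analytic subgroups}\label{s:trans}

The following is a weak $p$-adic case of Waldschmidt's theorems on analytic subgroups \cite{Wal83,Wal11}. Since we need a bound which does not depend on the field of definition of the points, we give the proof, following his method.

\begin{prop}\label{prop:trans}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field $K$. Fix $v\mid p$, an embedding $\overline K\subset\overline K_v$, and a proper subspace $\mathfrak s\subset\Lie A\otimes_KK_v$. Then the group of points $P\in A(\overline K)$ with $\log P\in\mathfrak s\otimes\overline K_v$ has rank at most $2g^2$.
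\end{prop}

\begin{proof}
Let $s=\dim\mathfrak s\le g-1$. Embed $A$ in projective space over $K$, with the origin at $(1:0:\dots:0)$. Choose coordinates $z_1,\dots,z_s$ on $\mathfrak s$, scaled so that the functions $(x_i/x_0)\circ\exp$ lie in $\cO_v[[z_1,\dots,z_s]]$.

Let $P_1,\dots,P_\ell$ be independent points of the group in question. Replacing them by multiples, we may assume that they lie in $\exp(p\overline\Z_p^{\,s})$. In what follows $R$ is a large integer, and the positive constants $c_i$ are independent of $R$. Put
\[\delta=R^{2g},\qquad\eta=\delta R^2,\qquad N=c_1\eta,\]
where the integer $c_1$ will be chosen below.

There are at least $\delta^g/g!$ monomials of degree $\delta$ which are linearly independent on $A$. Their combinations with integer coefficients in $[0,e^\eta]$ number at least $\exp(\delta^{g+1}R^2/g!)$. For such a combination $\Phi$, consider the Taylor coefficients of $(\Phi/x_0^\delta)\circ\exp$ of total degree less than $N$, taken modulo $p^N$. The number of possibilities for these is at most
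\[\exp(c_2N^{s+1})\le\exp(c_2c_1^g\delta^{g+1}).\]
For large $R$ the pigeonhole principle gives a form $\Phi$ of degree $\delta$, non-zero on $A$, with integer coefficients bounded by $e^\eta$, such that
\[|(\Phi/x_0^\delta)(\exp z)|_p\le p^{-N}\qquad\text{for all }z\in p\overline\Z_p^{\,s}.\]

Let $P=\sum n_jP_j$ with $0\le n_j\le gR$. This point is defined over a fixed number field, and its logarithmic height is at most $c_3R^2$. By the product formula, $(\Phi/x_0^\delta)(P)$ is either zero or of $p$-adic absolute value at least $e^{-c_4\eta}$, where $c_4$ does not depend on $c_1$. We choose $c_1$ so that $c_1\log p>c_4$. Then $\Phi$ vanishes at all these points.

We now use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Phi}. Suppose that a form of degree $\delta$, non-zero on $A$, vanishes on all sums of $g$ elements of a finite set $\Xi\ni0$. The estimate provides a proper abelian subvariety $B\subset A_{\overline K}$ with $|(\Xi+B)/B|\le c_5\delta^g$. Here $B=0$. Taking $\Xi=\{\sum n_jP_j:0\le n_j\le R\}$, we obtain $R^\ell\le c_5R^{2g^2}$, and so $\ell\le2g^2$.
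\end{proof}

\section{Selmer groups and Mordell--Weil groups}\label{s:global}

We return to the notation of \S\ref{ss:main}, and assume that $v$ is generic for $A$. By (G1), both $K_n=K\otimes\Q_{(n)}$ and $K_{v,n}=K_v\otimes\Q_{(n)}$ are fields. Let $V^+\subset V^0\subset V_v$ and $V_W$ be the inductions to $G_\Qp$ of $U^+\subset U^0\subset U$ and $W$. Write $V_A=V_W\oplus V'$.

\subsection{Duality}\label{ss:dual}
By Shapiro's lemma, $H_n(V_v\oplus V')$ is the primitive part of the cohomology of $U$ at the places of $K_n$ above $p$. Local duality gives it a non-degenerate $\Qp$-bilinear form. Two subspaces are equal to their own orthogonal complements.

The first is $L_n(V_v)\oplus L_n(V')$, which is the primitive part of the image of the local Kummer maps \cite[Example 3.11]{BK}.

The second is the primitive part $\widetilde Y_n$ of the image of $H^1(\cO_{K_n}[1/S],U)$, where $S$ is a finite set containing $p$ and the primes of bad reduction. This follows from Poitou--Tate duality, since the local cohomology of $U$ vanishes away from $p$. The second global Iwasawa cohomology group is finitely generated, so it has no $\Phi_{p^n}(\gamma)$-torsion for large $n$. For such $n$, the space $\widetilde Y_n$ is therefore spanned over $k_n$ by the images of a fixed finite set of global Iwasawa classes.

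Let $n$ be large. Then $H_n(V^+)$ and $H_n(V^0)$ are subspaces of $H_n(V_v)$, each the orthogonal complement of the other, with quotient $H_n(V_W)$. The map $\exp^*$ takes values in $\mathrm{Fil}^0$, so it vanishes on $H_n(V^+)$. Hence
\[H_n(V^+)\subset L_n(V_v)\subset H_n(V^0),\qquad L_n(V_W)=L_n(V_v)/H_n(V^+).\]
The equality holds because $\mathrm{Fil}^0\DdR(V^0)=\mathrm{Fil}^0\DdR(V_W)$. Define
\begin{align*}
Y_n&=\text{the image of }\widetilde Y_n\cap H_n(V^0\oplus V')\text{ in }H_n(V_A),\\
Y_{n,W}&=\text{the projection of }Y_n\cap\bigl(H_n(V_W)\oplus L_n(V')\bigr)\text{ to }H_n(V_W).
\end{align*}
If $J$ denotes the isotropic subspace $H_n(V^+)\oplus L_n(V')$, then $Y_{n,W}$ is the image of $\widetilde Y_n\cap J^\perp$ in $J^\perp/J$. It is therefore its own orthogonal complement. Thus both $Y_{n,W}$ and $L_n(V_W)$ have half the dimension of $H_n(V_W)$.

\begin{prop}\label{prop:sel}
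For all large $n$, the projection of $Y_n\cap L_n(V_A)$ to $H_n(V_W)$ is zero.
\end{prop}

\begin{proof}
Suppose not, and choose a non-principal ultrafilter containing the set of $n$ for which the statement fails. Let $\bY$ and $\bY_W$ be the ultraproducts of the $Y_n$ and the $Y_{n,W}$. The ultraproduct of the $\widetilde Y_n$ is spanned by Iwasawa classes, so it is defined over $F$. By the functoriality of $M$, the subspace $\bY\subset\bk\otimes_FM(V_A)$ is also defined over $F$.

Consider the following condition on a point $L$ of $Z(V_A)$: the intersection $\bY\cap L$ has non-zero projection to $M(V_W)$. It is a constructible condition, defined over $F$. It holds at $\bL(V_A)$, which lies over the generic point of $Z(V_A)$. So it holds on an open subvariety $Z^\circ$ containing $\bL(V_A)$.

Extend scalars to the field $\Omega$ of Lemma~\ref{lem:field}, so that $M(V_A)$ becomes $\Omega\otimes V_A$. The group $\prod_\sigma\Sp(W_\sigma)$ is perfect. By (G2) and Theorem~\ref{local}, it therefore preserves $Z(V_A)_\Omega$. Hence, for all $s$ in a non-empty open subset of this group,
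\[s\bL(V_A)=s\bL(V_W)\oplus\bL(V')\in Z^\circ(\Omega).\]
For such $s$ we have $\bY_W\cap s\bL(V_W)\neq0$.

On the other hand, $D(V_W)$ is a vector space over $\cE'$. The decomposition of $\Omega\otimes_\cE D(V_W)$ according to the embeddings of $\cE'$ is the decomposition $\bigoplus_\sigma\Omega\otimes W_\sigma$. The group $\Aut(\Omega/\bk\cE)$ permutes these summands transitively. It preserves $\bY_W$ and $\bL(V_W)$, since these are defined over $\bk$. Both subspaces are half-dimensional by \S\ref{ss:dual}, and so are balanced by Lemma~\ref{lem:bal}. This contradicts Proposition~\ref{prop:lin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathfrak s$ be the image of $\DdR(U^+)$ in
\[\DdR(U)/\mathrm{Fil}^0=\Lie A\otimes_KK_v .\]
Its dimension is $\dim U^+=g-h<g$.

The local Kummer map is the composite of the logarithm of $A$ with the Bloch--Kato exponential, and the latter is injective \cite[Examples 3.10.1 and 3.11]{BK}. By functoriality, the exponential sends the primitive part of $\mathfrak s\otimes_{K_v}K_{v,n}$ into $H_n(V^+)$. For large $n$ both spaces have dimension $(g-h)[K_v:\Qp]$ over $k_n$, so the first maps onto the second.

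Let $n$ be large, and let $P$ lie in the primitive part of $A(K_n)\otimes\Q$. Its Kummer class lies in $\widetilde Y_n$ and satisfies the local conditions. By Proposition~\ref{prop:sel}, its component at $v$ lies in $H_n(V^+)$. Hence $\log P\in\mathfrak s\otimes K_{v,n}$. By Proposition~\ref{prop:trans}, the sum of all these primitive parts is finite-dimensional. So $A(K_\infty)\otimes\Q=A(K_{n_0})\otimes\Q$ for some $n_0$.

The torsion subgroup of $A(K_\infty)$ is finite, by a theorem of Ribet \cite{Ribet}. Let $e$ be its order. For $P\in A(K_\infty)$ and $\tau\in\mathrm{Gal}(K_\infty/K_{n_0})$, the point $\tau P-P$ is torsion. Therefore $eA(K_\infty)\subset A(K_{n_0})$, and $A(K_\infty)$ is finitely generated.
\end{proof}

\section{Examples}\label{s:ex}

In this section $p$ is odd and $p\equiv2\pmod3$.

\begin{lem}\label{lem:noCM}
Let $E/\Qp$ be an elliptic curve with $j=j(E)\neq0$, such that $v_p(j)$ is positive and prime to $3$. Then the image of $G_\Qp$ in $\GL(V_pE)$ is open.
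\end{lem}

\begin{proof}
The curve has potentially good reduction. The reduction $\overline E$ has invariant $0$, so it is supersingular. By a theorem of Serre \cite[Ch.~IV, Appendix]{Serre}, the image is open unless the geometric endomorphism algebra of $E[p^\infty]$ is a quadratic field $C$. Suppose that it is, and regard $C$ as a subfield of the quaternion algebra $\End(\overline E)\otimes\Qp$.

The valuation of the discriminant is prime to $3$. So the group of automorphisms of $\overline E$ through which inertia acts contains an element $\omega$ of order $3$. This element normalizes $C$. Having odd order, it centralizes $C$, and so it lies in $C$.

Let $s\ge0$ be minimal such that $p^s\omega$ is an endomorphism of $E[p^\infty]$. By the Serre--Tate theorem, $E$ has complex multiplication by the order $\Z[p^s\omega]$. As $j\ne0$, we have $s\ge1$. Then $\Q(\omega,j)$ is the ring class field of conductor $p^s$, which is totally ramified at $p$ over $\Q(\omega)$, of degree $p^{s-1}(p+1)/3>1$. This is incompatible with $j\in\Qp$.
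\end{proof}

The lemma applies, for instance, to $y^2=x^3+px+p$.

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
At $v$ the representation $U$ has open image, by Lemma~\ref{lem:noCM}, so $W=U$. At the other places above $p$ it is reducible. Hence $v$ is generic by Example~\ref{ex}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Take $E$ as in Lemma~\ref{lem:noCM}. Let $E'/\Qp$ have good reduction, with trace of Frobenius equal to $2$. Then $E'$ is ordinary and has a rational point of order $2$. Glue $E$ and $g-1$ copies of $E'$ into a chain, along rational points killed by $2$. The result is a stable hyperelliptic curve of compact type over $\Qp$. Its involution has a smooth rational fixed point, and its Jacobian is $A_0=E\times E'^{\,g-1}$.

The stack of stable hyperelliptic curves is smooth, with the smooth curves dense in it. So our curve is a $p$-adic limit of smooth curves $y^2=f(x)$, with $f\in\Zp[x]$ of degree $2g+1$. Let $A$ be the Jacobian of such a curve which is close enough to the chain. Then $A$ has potentially good reduction, with the same geometric special fibre as $A_0$. Hence $\dim W=2$. Moreover, for any prescribed $k$, Krasner's lemma allows us to assume that $A[p^k]\cong A_0[p^k]$ as Galois modules.

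By a theorem of Zassenhaus, the solvable subgroups of $\GL_{2g}(\Qp)$ have bounded derived length. The image of $G_\Qp$ on $V_pA_0$ is not solvable, so for some $k$ its image on $A_0[p^k]$ has derived length exceeding that bound. The image on $V_pA$ is then not solvable either.

The conditions of Example~\ref{ex} therefore hold for all $f$ in a non-empty open subset of the polynomials of degree $2g+1$ over $\Zp$. A positive proportion of the integer polynomials lie in this subset. By Hilbert's irreducibility theorem, those outside a set of density zero have Galois group $S_{2g+1}$. For these the Jacobian is geometrically simple, by Zarhin's theorem \cite{Zarhin}, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
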